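\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\EE}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\renewcommand{\phi}{\varphi}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\pr}{pr}

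\title{On compact sets, measurable equidecomposition, and Gardner's conjecture in $\RR^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $n\ge 1$ we construct two compact subsets of $\RR^n$ which are equidecomposable by translations, but which admit no equidecomposition with Lebesgue measurable pieces, even if all isometries are allowed and null sets are ignored. This disproves a conjecture of Gardner from 1991. It also shows that the cancellation law fails for Borel and for Lebesgue equidecomposability in $\RR^n$. The two sets belong to a large family of compact sets which have equal measure and cover each other, and within this family we determine exactly which pairs are equidecomposable and which are Lebesgue equidecomposable. This strengthens a theorem of Cie\'sla and Grabowski.
\end{abstract}

\tableofcontents

\section{Introduction}

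Two subsets $X$ and $Y$ of $\RR^n$ are called \emph{equidecomposable} if $X$ has a finite partition whose pieces can be moved by elements of $\Iso(\RR^n)$ so as to form a partition of $Y$. If the pieces can be taken Lebesgue measurable (resp.\ Borel), then $X$ and $Y$ are \emph{Lebesgue} (resp.\ \emph{Borel}) \emph{equidecomposable}. The word \emph{essentially} indicates that $X$ and $Y$ may first be changed by null sets. We say that $X$ and $Y$ \emph{cover each other} if each is contained in finitely many isometric copies of the other. Lebesgue measure is denoted by $\mu$, and $kX$ stands for a union of $k$ disjoint translates of a bounded set $X$.

Bounded sets with non-empty interior in $\RR^3$ are all equidecomposable~\cite{BT}, and they are Lebesgue equidecomposable as soon as their measures agree~\cite{GMP22}. General compact sets are much less well understood. Grabowski, M\'ath\'e and Pikhurko~\cite{GMP22} proved that if $X$ is a \emph{domain of expansion} (equivalently, the action of the isometry group has local spectral gap with respect to $X$), then a measurable set is essentially Lebesgue equidecomposable with $X$ if and only if the two sets have the same measure and essentially cover each other. Cie\'sla and Grabowski showed that this criterion does not extend to all compact sets.

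\begin{theorem}[\cite{CG}]\label{thm-CG}
In $\RR^3$ one can find two compact sets of equal positive measure which cover each other without being essentially equidecomposable. Moreover, some compact set of positive measure fails to be a domain of expansion.
\end{theorem}

The obstruction in Theorem~\ref{thm-CG} is set-theoretic: no choice of pieces works. It leaves open the natural repair of the criterion, namely that compact sets of equal measure which \emph{are} equidecomposable should also be Lebesgue equidecomposable. For amenable groups of isometries, this repair is a special case of the following conjecture.

\begin{conjecture}[{Gardner~\cite[Conjecture 6]{Gar}}]\label{conj-gardner}
If two bounded measurable subsets of $\RR^n$ are equidecomposable using an amenable group of isometries, then they are Lebesgue equidecomposable.
\end{conjecture}

The conjecture would deduce the measurable circle squaring of~\cite{GMP17} directly from the theorem of Laczkovich~\cite{L90}. It has been confirmed for suitably equidistributed sets by Cie\'sla and Sabok~\cite{CS} and by Bowen, Kun and Sabok~\cite{BKS2}. In the other direction, Kun~\cite{Kun}, building on an example of Laczkovich~\cite{L88}, showed that the measurable equidecomposition cannot always be found inside the given amenable group. His sets are two intervals of equal length, so a single additional translation suffices for them. As far as we know, the conjecture itself has remained open. Our first result is that it fails in every dimension, already for compact sets and for translations.

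\begin{theorem}\label{thm-main}
For every $n\ge 1$ there are compact sets $X,Y\subset\RR^n$ of the same positive measure which are equidecomposable by translations, and which are not essentially Lebesgue equidecomposable.

Furthermore, $kX$ and $kY$ are Borel equidecomposable by translations when $k$ is even, and they are not essentially Lebesgue equidecomposable when $k$ is odd.
\end{theorem}

In the negative statements all isometries of $\RR^n$ are allowed. Theorem~\ref{thm-main} is a special case of our second result, which also contains Theorem~\ref{thm-CG}. For $\xi\in\{0,1\}^{\NN\times\NN}$ we write $\xi_j:=\xi(\cdot,j)$.

\begin{theorem}\label{thm-family}
For every $n\ge1$ there are compact sets $X(\eta,\xi)\subset\RR^n$, depending continuously (in the Hausdorff metric) on $\eta\in\{0,1\}^{\NN}$ and $\xi\in\{0,1\}^{\NN\times\NN}$, which all have the same positive measure, cover each other by translations, and have the following properties.
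\begin{enumerate}[(a)]
\item If $\eta\ne\eta'$, then $X(\eta,\xi)$ and $X(\eta',\xi')$ are not essentially equidecomposable.
\item $X(\eta,\xi)$ and $X(\eta,\xi')$ are always equidecomposable by translations, and $2X(\eta,\xi)$ and $2X(\eta,\xi')$ are always Borel equidecomposable by translations.
\item Let $k$ be odd. Then $kX(\eta,\xi)$ and $kX(\eta,\xi')$ are essentially Lebesgue equidecomposable if and only if $\xi_j=\xi'_j$ for all but finitely many $j$.
\end{enumerate}
\end{theorem}

The parity of $k$ and the absence of interior points in our examples are both unavoidable. This is shown by the next statement, which follows quickly from the matching theory of~\cite{BKS1}.

\begin{theorem}\label{thm-positive}
Let $X,Y\subset\RR^n$ be bounded measurable sets which are equidecomposable using an amenable group of isometries.
\begin{enumerate}[(a)]
\item The sets $2X$ and $2Y$ are Lebesgue equidecomposable.
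\item If $X$ has non-empty interior, then $X$ and $Y$ are Lebesgue equidecomposable.
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}[(a)]
\item By the criterion of~\cite{GMP22} quoted above, none of the sets $X(\eta,\xi)$ is a domain of expansion.

\item The \emph{cancellation law} says that an equidecomposition of $kX$ with $kY$ yields one of $X$ with $Y$. It is classical for arbitrary pieces. Failures for particular groups and algebras of sets were found in~\cite{GL,L91}. Theorem~\ref{thm-main} shows that it fails for Borel pieces and for Lebesgue measurable pieces, both for $\Iso(\RR^n)$ and for the group of all translations.

\item Question 1.1 of~\cite{CG} asks for a description of the compact sets equidecomposable with a given one. The relation on $\xi$ in Theorem~\ref{thm-family}(c) is the relation $E_1$, which by a theorem of Kechris and Louveau~\cite{KL} is not Borel reducible to the orbit relation of any Borel action of a Polish group. So essential Lebesgue equidecomposability of compact sets has no Borel complete invariants of this kind (such as real numbers, or countable structures up to isomorphism). This is so even among sets which are all equidecomposable by translations.

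\item The basic obstruction we use is Laczkovich's~\cite{L88}: a Borel graph whose components are bi-infinite paths need not have a measurable perfect matching. The fact that this obstruction survives the addition of edges of bounded length appears in~\cite{MU,Kun,BKS2}. From~\cite{CG} we take the idea of finding, for each finite set of isometries, a part of the set which these isometries move into the complement, and the idea of attaching different translated parts to a common set. The main new difficulty is that the isolated part must now contain entire bi-infinite paths, whose steps come from one fixed finite set.

\item The number of pieces in our equidecompositions is large, and we do not determine the least possible number.
\end{enumerate}
\end{remark}

\paragraph{Outline} Section~\ref{sec-prelim} provides a set of very small dimension which contains walks to points arbitrarily close to $0$. In Section~\ref{sec-model} we build, near such a set, a graph of positive measure which consists of bi-infinite paths and has no measurable perfect matching. In Section~\ref{sec-tracks} we shrink this graph and replace its edges by long paths with steps in a fixed finite set, so that prescribed translations create no shortcuts. We call the result a block. In Section~\ref{sec-app} we arrange countably many blocks so that every finite set of isometries leaves one of them isolated, and we prove Theorems~\ref{thm-main}, \ref{thm-family} and~\ref{thm-positive}.

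\section{Preliminaries}\label{sec-prelim}

We fix $n\ge1$ and write $\NN=\{0,1,\ldots\}$. Vectors are identified with the corresponding translations, and $e_1,\dots,e_n$ is the standard basis. A set is \emph{within $\de$ of} $K$ if each of its points is at distance at most $\de$ from $K$.

\subsection{Thin sets}

By $\dim$ we mean upper box dimension. It is subadditive on products and does not increase under Lipschitz maps. A bounded subset of $\RR^m$ of dimension less than $m$ is null, and a set of dimension less than $1$ contains no segment. We call a set \emph{thin} if it is compact and has dimension less than $1/5$.

Let $\Delta:=n(n+1)/2$ be the dimension of the manifold $\Iso(\RR^n)$. The next lemma says that a single isometry cannot cause many collisions between generic translates of a thin set.

\begin{lemma}\label{lem-generic}
Let $K\subset\RR^n$ be thin and let $J\ge1$. For almost every $(x_1,\dots,x_J)\in(\RR^n)^J$ the following holds. For every $\ga\in\Iso(\RR^n)$, there are fewer than $6\Delta$ indices $l$ such that $\ga(x_l+K)$ meets $x_{l'}+K$ for some $l'\neq l$.
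\end{lemma}

\begin{proof}
Suppose that some $\ga$ has at least $6\Delta$ such indices, and choose one $l'$ for each of them. Every subgraph of the graph with edges $\{l,l'\}$ has at most as many edges as vertices, so this graph is $3$-colourable. Hence there is a set $I$ of $2\Delta$ such indices with $l'\notin I$ for all $l\in I$. For $l\in I$ we have $x_l=\ga^{-1}(x_{l'}+z'_l)-z_l$ with $z_l,z_l'\in K$.

Thus $(x_1,\dots,x_J)$ lies in the image of $\Iso(\RR^n)\times K^{4\Delta}\times(\RR^n)^{J-2\Delta}$ under one of finitely many locally Lipschitz maps. These images are null, because $\Delta+\frac45\Delta+n(J-2\Delta)<nJ$.
\end{proof}

\subsection{Walks in a set of small dimension}

For a finite symmetric set $S$, an \emph{$S$-walk} is a finite sequence whose consecutive differences lie in $S$. An \emph{$S$-path} is an $S$-walk without repetitions.

Let $d\ge2$, let $\beta\in(0,\frac12)$ be the root of $x^d+2x=1$, and put
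$$
\la:=\beta^{d-1},\qquad S_0:=\{0,\pm1,\pm\beta,\dots,\pm\beta^{d-1}\},\qquad P:=S_0+S_0+S_0,
$$
$$
L:=\Big\{\sum_{j\ge0}\la^jp_j\colon p_j\in P\Big\}.
$$
The compact set $L$ satisfies $L=P+\la L$, so
$$
\dim L\le\frac{\log|P|}{\log(1/\la)}\le\frac{3\log_2(2d+1)}{d-1}.
$$
We fix $d$ so large that $\dim L<\frac1{5n}$. In particular $L^n$ is thin.

\begin{lemma}\label{lem-walk}
For every $j\in\NN$ there is an $S_0$-walk in $L$ from $0$ to $\la^j$.
\end{lemma}

\begin{proof}
We have $\la S_0\subset P$, since $\la\in S_0$ and $\la\beta^i=\beta^{i-1}-2\beta^i$ for $1\le i\le d-1$. For $j=0$ take the walk $0,1$. Given a walk for $j$, multiply it by $\la$ and replace each step by three steps from $S_0$. The resulting walk lies in $\la L+P=L$.
\end{proof}

We fix such a walk for each $j$, and denote its vertex set by $V_j\subset L\cap\ZZ[\beta]$.

\section{No measurable matching near a thin set}\label{sec-model}

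This section is devoted to the proof of the following proposition. A set of edges will be called measurable if the corresponding set of pairs $(a,s)\in\RR^n\times\Sigma$, with $a\in A$ and $a+s\in B$ the endpoints, is measurable.

\begin{proposition}\label{prop-model}
There are a thin set $Z\subset\RR^n$ with $Z-Z\subset\ZZ^n+(L-L)^n$ and a finite set $\Sigma\subset\ZZ[\beta]^n\setminus\{0\}$ with the following property. For every $\de>0$ and every null set $N$ there is a Borel bipartite graph $G$, with disjoint parts $A,B\subset\RR^n\setminus N$, such that:
\begin{enumerate}[(a)]
\item Every component of $G$ is a bi-infinite path, and $b-a\in\Sigma$ whenever $a\in A$ is adjacent to $b\in B$.
\item $A\cup B$ is within $\de$ of $Z$. The sets $Z\cup A$, $Z\cup B$ and $Z\cup A_s$ $(s\in\Sigma)$ are compact, where $A_s:=\{a\in A\colon a\text{ is adjacent to }a+s\}$.
\item $\mu(A)>0$, and there is a Borel bijection $A\to B$ which moves each point by a vector in $\Sigma$. In particular $\mu(A)=\mu(B)$.
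\item No measurable set of edges covers almost every vertex exactly once.
\end{enumerate}
\end{proposition}

The graph will be the contour of a one-ended forest, with some of the edges twisted. The advantage of a forest is that we can cut off finite branches, and thereby make holes, without disturbing the rest.

\subsection{A forest}

Let $\Sigma_0:=S_0^n$, and put
$$
Q_i:=[0,\la^i]^n,\qquad U_i:=V_{i+1}^n+Q_i,\qquad Z_j:=L^n\cup\bigcup_{i\ge j}U_i .
$$
The sets $Z_j$ are compact, decreasing and of positive measure. Since $Z_j\subset L^n+Q_j$, their intersection is $L^n$.

Every point of $U_i$ is joined to $Q_{i+1}\subset U_{i+1}$ by a $\Sigma_0$-walk inside $U_i$, whose length is bounded in terms of $i$. Indeed, we can first walk to a point $x\in Q_i$. Then, as long as some coordinate $x_k$ exceeds $\la^{i+1}$, we pass from $x$ to $x-\la^{i+1}e_k\in Q_i$ along the set $x-\la^{i+1}e_k+V_{i+1}e_k\subset U_i$.

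Let $\Omega:=Z_0\setminus(L^n+\ZZ[\beta]^n)$, which is conull in $Z_0$. Each $x\in\Omega$ lies in $Z_j\setminus Z_{j+1}$ for exactly one $j$, and then $x\in U_j$. Let $g(x)$ be the second vertex of a shortest $\Sigma_0$-walk inside $Z_j$ from $x$ to $Z_{j+1}$, with ties broken by a fixed ordering of $\Sigma_0$. The map $g\colon\Omega\to\Omega$ is Borel and preserves each $\Omega\cap Z_j$. Every forward orbit enters $Z_j$ after a number of steps bounded in terms of $j$. In particular $g$ has no periodic points. We think of $g(x)$ as the parent of $x$.

Let $\pi_j(x)$ be the first of the points $x,g(x),g^2(x),\ldots$ which lies in $Z_j$, and let $C_j(x):=\pi_j^{-1}(\pi_j(x))$. The classes $C_j(x)$ have size at most some constant $M_j$. They increase with $j$, and $|C_j(x)|\to\infty$ for every $x$. If $x\notin Z_j$, then $C_j(x)$ contains $g(x)$ and all descendants of $x$. So every point has finitely many descendants.

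\subsection{Twisting and pruning}

\begin{lemma}\label{lem-twist}
There is a Borel map $\tau\colon\Omega\to\{\pm1\}$ such that every measurable function $o\colon\Omega\to\{-1,0,1\}$ satisfying $o(g(x))=\tau(x)o(x)$ a.e.\ vanishes a.e.
\end{lemma}

\begin{proof}
Let $\EE_jh(x)$ be the average of $h$ over $C_j(x)$. As translations preserve $\mu$, the operator $\EE_j$ preserves integrals and is a contraction of $L^2(\Omega)$. Fix bounded Borel functions $h_1,h_2,\ldots$ such that every tail of this sequence is dense in $L^2(\Omega)$. Starting with $j_0=0$ and $o_0=1$, we construct integers $j_0<j_1<\cdots$ and Borel maps $o_k\colon\Omega\to\{\pm1\}$ such that
\begin{equation}\label{eq-twist}
o_{k+1}/o_k\text{ is constant on each class }C_{j_k}(x),\qquad\|\EE_{j_{k+1}}(o_{k+1}h_{k+1})\|_2\le\tfrac1{k+1}.
\end{equation}

Suppose that $j_k$ and $o_k$ are given, let $h=h_{k+1}$, and let $j>j_k$. Each class $C=C_j(x)$ is a union of classes $C'$ of the form $C_{j_k}(y)$. If we multiply $o_k$ by an independent random sign on each $C'$, the resulting function $o_{k+1}$ has the property that the mean square of $\sum_Co_{k+1}h$ is at most $\|h\|_\infty^2\sum_{C'}|C'|^2$. On each $C$ we take the lexicographically first choice of signs which achieves this bound. Then
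$$
\|\EE_j(o_{k+1}h)\|_2^2\le\|h\|_\infty^2\int_\Omega\frac{|C_{j_k}(x)|}{|C_j(x)|}\,d\mu(x).
$$
The right-hand side tends to $0$ as $j\to\infty$, by dominated convergence. So a large $j$ can serve as $j_{k+1}$.

Define $\tau(x):=o_k(x)o_k(g(x))$, where $k$ is any index with $x\notin Z_{j_k}$. By~\eqref{eq-twist} the value does not depend on $k$. If $o$ is as in the statement, then $o_ko$ is constant on almost every class $C_{j_k}(x)$. Hence
$$
\|o\|_2=\|\EE_{j_k}(o_ko)\|_2\le\|o-h_k\|_2+\tfrac1k
$$
for all $k\ge1$, and so $o=0$ a.e.
\end{proof}

For $F\subset\Omega$ and $x\in F$ let $\ch_F(x):=\{y-x\colon y\in F,\ g(y)=x\}\subset\Sigma_0$. This set records the children of $x$ in $F$.

\begin{lemma}\label{lem-prune}
Let $N$ be a null set and let $i\in\NN$. There is a Borel set $F\subset(\Omega\cap Z_i)\setminus N$ with $\mu(F)>0$ and $g(F)\subset F$, such that $F\cup L^n$ is compact and the maps $g(x)-x$, $\tau(x)$ and $\ch_F(x)$ are locally constant on $F$.
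\end{lemma}

\begin{proof}
We may assume that $N$ is Borel. Let $F_i:=(\Omega\cap Z_i)\setminus(N+\ZZ[\beta]^n)$. Suppose that $j>i$ and that we have defined a Borel set $F_{j-1}$ with $g(F_{j-1})\subset F_{j-1}$. By Lusin's theorem there is a compact set $K_j\subset F_{j-1}\setminus Z_j$ on which $g(x)-x$, $\tau(x)$ and $\ch_{F_{j-1}}(x)$ are locally constant, and such that $D_j:=F_{j-1}\setminus(Z_j\cup K_j)$ has measure less than $2^{-j-1}\mu(F_i)/M_j$. Let
$$
F_j:=F_{j-1}\setminus\{x\in\Omega\setminus Z_j\colon\pi_j(x)\in\pi_j(D_j)\}.
$$
We have removed a set of measure at most $M_j\mu(D_j)$. Moreover $g(F_j)\subset F_j$ and $F_j\setminus Z_j\subset K_j$, and no point of $F_j\setminus Z_j$ has lost a child.

Let $F:=\bigcap_jF_j$. Then $\mu(F)\ge\mu(F_i)/2$ and $g(F)\subset F$. Also $\ch_F=\ch_{F_{j-1}}$ on $F\setminus Z_j$, since a point of this set loses no child at step $j$ or later.

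Let $x\in\overline F\setminus L^n$. For all large $j$ we have $x\notin Z_j$. As $Z_j$ is closed, $x$ lies in the closure of $F\setminus Z_j$, and so $x\in K_j\subset F_{j-1}$. Therefore $x\in F$, which shows that $F\cup L^n$ is compact. Finally, for such $j$ the set $F\setminus Z_j$ is a neighbourhood of $x$ in $F$ contained in $K_j$. This gives the local constancy.
\end{proof}

\subsection{The contour}

\begin{proof}[Proof of Proposition~\ref{prop-model}]
Fix $v\in\ZZ^n$ with $|v|>\diam Z_0$, let $r_0:=|\Sigma_0|$, and put
$$
Z:=L^n+\{1,\dots,r_0+3\}v,\qquad\Sigma:=\Sigma_0+\{1,\dots,r_0+2\}v .
$$
We have $0\notin\Sigma$, because $0\in\Sigma_0\subset Z_0$. Given $\de$ and $N$, choose $i$ so that $Z_i$ is within $\de$ of $L^n$. Let $F$ be given by Lemma~\ref{lem-prune} for this $i$ and the null set $N+\ZZ v$.

For $y\in F$ let $x_1,\dots,x_r$ be the children of $y$ in $F$, listed according to a fixed ordering of $\Sigma_0$. Here $0\le r\le r_0$. We associate with $y$ the points
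$$
a(y,-1):=y+v,\qquad a(y,1):=y+2v,\qquad b_l(y):=y+(l+3)v\quad(0\le l\le r).
$$
By the choice of $v$, all these points, for all $y\in F$, are distinct. Let $A$ consist of the points $a(y,\pm1)$ and let $B$ consist of the points $b_l(y)$. For each $y$ consider the list
$$
a(y,-1),\ \ a(x_1,-\tau(x_1)),\ a(x_1,\tau(x_1)),\ \ \dots,\ \ a(x_r,-\tau(x_r)),\ a(x_r,\tau(x_r)),\ \ a(y,1),
$$
and join $b_l(y)$ to its terms number $2l+1$ and $2l+2$. This defines $G$.

(a) The edges have the required differences. The point $a(x,\pm1)$ occurs only in the lists of $x$ and of $g(x)$, so $G$ is $2$-regular. By induction on the number of descendants, the points associated with $y$ and with its descendants in $F$ form a path $I_y$ from $a(y,-1)$ to $a(y,1)$. The path $I_{g(y)}$ extends $I_y$ at both ends. So all components are bi-infinite paths.

(b) The first statement is clear. The number $r$, and the vectors from $a(y,\pm1)$ to its neighbours, are determined by $\ch_F(y)$, $\tau(y)$, $g(y)-y$ and $\ch_F(g(y))$. These are locally constant functions of $y\in F$. Since $F\cup L^n$ is compact, the sets in (b) are compact.

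(c) We have $\mu(A)=2\mu(F)>0$. Map $a(y,-1)$ to $b_0(y)$, and map $a(x_l,1)$ to $b_l(y)$, where $x_l$ is the $l$-th child of $y$.

(d) Suppose that there is such a set of edges. It restricts to a perfect matching on the components outside a null set. We orient each of these components so that the matching edges point from $A$ to $B$. Let $o(y)=1$ if this orientation runs through $I_y$ from $a(y,-1)$ to $a(y,1)$, and let $o(y)=-1$ otherwise. Thus $o(y)=1$ exactly when $a(y,-1)$ is matched to $b_0(y)$, so $o$ is measurable. By the definition of the lists, $o(g(x))=\tau(x)o(x)$ for a.e.\ $x\in F$.

Use this equation to extend $o$ to the points of $\Omega$ whose forward orbit meets $F$, and put $o=0$ elsewhere. The resulting function contradicts Lemma~\ref{lem-twist}.
\end{proof}

\section{No ``shortcuts'' between tracks}\label{sec-tracks}

We will use copies of $G$ scaled by factors $c_j\to0$. In this section each scaled edge is replaced by a path, called its track, with steps in a finite set $S$ which does not depend on $j$.

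\subsection{Long loops}

Choose numbers $\theta_s,\theta'_s\in(0,1)$, for $s\in\Sigma$, which are linearly independent over $\QQ$ modulo $\QQ(\beta)$. Let $H$ be the countable field generated by them and $\beta$. For each $\theta$ among these numbers, fix a $\QQ$-linear map $\phi_\theta\colon H\to\QQ$ which equals $1$ at $\theta$ and vanishes on $\QQ(\beta)$ and on the other chosen numbers. Let $\mathcal A$ be the countable group of affine maps $u\mapsto t_0+ut_1$, where $u$ is a real variable and $t_0,t_1\in H^n$.

Let $p/q\in(0,1)$ be a fraction in lowest terms. Let $(y_k,y'_k)$, for $0\le k\le4q$, be the lattice points on the boundary of $[0,q]^2$, listed in order, starting and ending at $(0,0)$. Write $\hat k:=\min(k,q)$. For $s\in\Sigma$ define $\omega_s(k)\in\mathcal A$ by
$$
\omega_s(k):=\big(\hat ku-\lfloor\hat kp/q\rfloor\big)s+\big(\{y_k\theta_s\}+\{y'_k\theta'_s\}\big)e_1,
$$
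where braces denote fractional parts. We note three properties.
\begin{itemize}
\item $\omega_s(0)=0$ and $\omega_s(4q)=(qu-p)s$.
\item The increments $\omega_s(k+1)-\omega_s(k)$ lie in a finite symmetric set $\mathcal S\subset\mathcal A$ which does not depend on $p/q$.
\item If $|qu-p|\le1$, then the value of $\omega_s(k)$ at $u$ has norm at most $2|s|+2$.
\end{itemize}

\begin{lemma}\label{lem-chord}
Let $\mathcal T\subset\mathcal A$ be finite and let $r>0$. For all but finitely many $p/q\in(0,1)$, the following holds for every $u\neq p/q$ which is close enough to $p/q$. If $t\in\mathcal T$, $|z|\le r$, and the value of $\omega_s(k)-\omega_{s'}(k')-t$ at $u$ is $(qu-p)z$, then $z\in\{0,s\}-\{0,s'\}$.
\end{lemma}

\begin{proof}
For a fixed $p/q$ there are finitely many maps $W=\omega_s(k)-\omega_{s'}(k')-t$. Hence, when $u$ is close enough to $p/q$, an equality $W(u)=(qu-p)z$ with $|z|\le r$ forces $W(p/q)=0$.

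There is a positive integer $h$, depending only on $\mathcal T$, such that each $\phi_\theta$ has absolute value at most $h$ on the first coordinate of $t(p/q)$. This is because $\phi_\theta$ is $\QQ$-linear and $0<p/q<1$. Apply the maps $\phi_\theta$ to the first coordinate of the equation $W(p/q)=0$. If $s=s'$, we obtain $|y_k-y_{k'}|\le h$ and $|y'_k-y'_{k'}|\le h$. If $s\ne s'$, we obtain $y_k,y'_k,y_{k'},y'_{k'}\le h$.

Assume that $q>h$. Then either $s=s'$ and $|k-k'|\le2h$, or both $k$ and $k'$ are at distance at most $2h$ from $\{0,4q\}$. In both cases we can write
$$
W=(qu-p)z_0+W_0,\qquad z_0\in\{0,s\}-\{0,s'\},
$$
where $W_0+t$ is a sum of at most $4h$ elements of $\mathcal S$. So $W_0$ belongs to a finite subset of $\mathcal A$ which does not depend on $p/q$, and $W_0(p/q)=0$. A non-zero affine map has at most one root. After excluding finitely many values of $p/q$, we conclude that $W_0=0$, and hence $z=z_0$.
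\end{proof}

\subsection{The choice of steps}

Let $M$ be the set of all well-defined quotients
$$
\frac{\kappa px-\kappa'p'x'+h}{\kappa qx-\kappa'q'x'-h'},\qquad x,x'\in L-L,\quad\kappa,\kappa',h,h'\in H,\quad p,q,p',q'\in\ZZ.
$$
It is a countable union of compact sets of dimension at most $4\dim L<1$, so it is meagre. By the Baire category theorem we can fix $f\in(0,1)\setminus M$ with the following property: for every finite $\mathcal T\subset\mathcal A$ and every $r\in\NN$, there are infinitely many $p/q$ such that $0<|qf-p|\le1$ and the conclusion of Lemma~\ref{lem-chord} holds for $u=f$.

From now on all elements of $\mathcal A$ are evaluated at $f$. Their values form the countable group $\Theta:=(H+Hf)^n$. Let $S_1\subset\Theta$ be the set of values of $\mathcal S$, and let
$$
S:=\{x\sigma\colon x\in S_0,\ \sigma\in S_1\}\subset\Theta .
$$
This is a finite symmetric set containing $0$. Finally, write $\Theta$ as the union of an increasing sequence of finite symmetric sets $\Theta_j\ni0$.

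\begin{proposition}\label{prop-tracks}
There are numbers $c_j$ with $0<|c_j|\le1$, and $S$-paths $W_{j,s}$ from $0$ to $c_js$ $(j\in\NN$, $s\in\Sigma)$, such that the following holds for the thin sets
$$
\La_j:=c_jZ+\bigcup_{s\in\Sigma}W_{j,s}.
$$
\begin{enumerate}[(a)]
\item Let $a,a'\in\RR^n$ with $|a-a'|\le\diam Z+2$. If $x\in c_ja+W_{j,s}$, $x'\in c_ja'+W_{j,s'}$ and $x-x'\in\Theta_j$, then $\{a,a+s\}\cap\{a',a'+s'\}\neq\emptyset$.
\item Every $t\in\RR^n\setminus\Theta$ belongs to $\La_j-\La_j$ for at most one $j$.
\item There is a compact set $\La$ which contains all the $\La_j$ and is a countable union of thin sets.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Pi_j:=\bigcup_{\sigma\in S_1}V_j\sigma$, which is a finite subset of $\Theta$ containing $0$. Choose pairwise distinct fractions $p_j/q_j$ with $0<|q_jf-p_j|\le1$ such that the conclusion of Lemma~\ref{lem-chord} holds at $f$ for some $r\ge\diam Z+2$ and all
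$$
t\in\la^{-j}(\Theta_j+\Pi_j-\Pi_j).
$$
Put $c_j:=\la^j(q_jf-p_j)$, and let $\omega_s$ refer to the fraction $p_j/q_j$.

The points $\la^j\omega_s(k)$ form a walk from $0$ to $c_js$ whose steps have the form $\la^j\sigma$ with $\sigma\in S_1$. Replace each such step by $\sigma$ times the walk from Lemma~\ref{lem-walk}. Erasing loops gives an $S$-path $W_{j,s}$, all of whose vertices have the form $\la^j\omega_s(k)+\nu$ with $\nu\in\Pi_j$.

(a) Write $x=c_ja+\la^j\omega_s(k)+\nu$ and $x'=c_ja'+\la^j\omega_{s'}(k')+\nu'$. Then
$$
\omega_s(k)-\omega_{s'}(k')-\la^{-j}(x-x'-\nu+\nu')=(q_jf-p_j)(a'-a).
$$
Hence $a'-a\in\{0,s\}-\{0,s'\}$, as required.

(b) We have $\La_j-\La_j\subset\Theta+c_j(L-L)^n$. Suppose that $t$ lies in this set for two indices $i\ne j$. Each coordinate of $t$ is then congruent modulo $H+Hf$ both to $c_ix$ and to $c_jx'$, for some $x,x'\in L-L$. So $c_ix-c_jx'=h+h'f$ with $h,h'\in H$, that is,
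$$
f\cdot(\la^iq_ix-\la^jq_jx'-h')=\la^ip_ix-\la^jp_jx'+h .
$$
Since $f\notin M$, the bracket vanishes, and therefore so does the right-hand side. As $p_i/q_i\ne p_j/q_j$, these two linear equations give $x\in H$. Thus $c_ix\in H+Hf$. This holds for every coordinate, so $t\in\Theta$.

(c) The thin set $\La_\infty:=\bigcup_{\sigma\in S_1}L\sigma$ contains every $\Pi_j$. Hence $\La_j$ is within $O(\la^j)$ of $\La_\infty$, and we can take $\La:=\La_\infty\cup\bigcup_j\La_j$.
\end{proof}

\subsection{Blocks}

Let us call a compact set $K\subset\RR^n$ \emph{porous} if $K-\rho\La_i$ is nowhere dense for all $i\in\NN$ and $\rho\in O(n)$. Translates, closed subsets and finite unions of porous sets are porous. The set $\La$ is porous, because $\La-\rho\La_i$ is compact and null.

Fix $j\in\NN$ and $\de\in(0,1]$. For $i\in\NN$ let $O_i:=\frac{c_i}{c_j}\bigcup_{\rho\in O(n)}\rho Z$. This is a Lipschitz image of the product of $Z$ with the unit sphere. So both $O_i$ and $Z-O_i$ are compact sets of dimension less than $n-1+\frac25$, and they are null. Choose a countable dense set $Y_i\subset\RR^n$ disjoint from $Z-O_i$. Apply Proposition~\ref{prop-model} with this $\de$ and with
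$$
N:=c_j^{-1}\La_j\cup\bigcup_i(Y_i+O_i).
$$
Then $Z\cup A$ is disjoint from $Y_i+O_i$. So the compact set $(Z\cup A)-O_i$ misses $Y_i$, and it is nowhere dense. Since $\La_i$ is a finite union of translates of $c_iZ$, it follows that $c_j(Z\cup A)$ is porous.

Now multiply the graph $G$ and the sets $A$, $B$, $A_s$ by $c_j$, keeping their names. The \emph{track} of the edge $\{a,a+c_js\}$, where $a\in A_s$, is the path $a+W_{j,s}$. Let $R$ be the union of $\La_j$ and of all the tracks, that is,
$$
R=\La_j\cup\bigcup_{s\in\Sigma}(A_s+W_{j,s}).
$$
We call $(R,A,B)$, or any translate of this triple, a \emph{block of shape $j$ and accuracy $\de$}. The construction gives the following properties.
\begin{enumerate}[(B1)]
\item The sets $R$, $\La_j\cup A$ and $\La_j\cup B$ are compact. The set $R$ is within $\de$ of $\La_j$. It is porous, being covered by finitely many translates of the porous set $c_jZ\cup A$.
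\item $A$ and $B$ are disjoint subsets of $R\setminus\La_j$ of the same positive measure.
\item If $x$ and $x'$ lie on the tracks of edges $e$ and $e'$, and $x-x'\in\Theta_j$, then $e$ and $e'$ have a common vertex. This is Proposition~\ref{prop-tracks}(a).
\end{enumerate}

For $C\in\{\emptyset,A,B\}$ let $R[C]$ be the disjoint union of $R$ and an \emph{extra copy} of $C$. Let $kR[C]$ be the disjoint union of $k$ copies of $R[C]$. Each point of $kR[C]$ has a \emph{position} in $R$. A map between such sets is a \emph{$T$-map} if it changes each position by a vector in $T$.

\begin{lemma}\label{lem-block}
\begin{enumerate}[(a)]
\item There is a bijective $S$-map $R[A]\to R[B]$, and there is a Borel bijective $S$-map $2R[A]\to2R[B]$.
\item There is a Borel bijective $(c_j\Sigma\cup\{0\})$-map $R[A]\to R[B]$.
\item If $C\in\{A,B\}$, then there is no bijective $\Theta_j$-map between conull subsets of $R[C]$ and $R[\emptyset]$.
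\item If $k$ is odd, then there is no measurable bijective $\Theta_j$-map between conull subsets of $kR[A]$ and $kR[B]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Using the axiom of choice, pick a perfect matching in every component of $G$. Since $0\in\Theta_j$, the tracks of the chosen edges are pairwise disjoint by (B3). For a chosen edge with track $a=x_0,x_1,\dots,x_m=b$, send the extra copy of $a$ to $x_0$, send $x_l$ to $x_{l+1}$ for $l<m$, and send $x_m$ to the extra copy of $b$. Fix all other points of $R$.

For the second statement we use all the edges. Three edges of a path cannot meet pairwise, so by (B3) each point of $R$ lies on at most two tracks. At each point we assign, in a Borel way, different copies of this point to the tracks through it. Similarly we assign the two extra copies of each vertex to the two edges at this vertex. Then we shift along every track as before.

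(b) Fix $R$ pointwise, and use Proposition~\ref{prop-model}(c) on the extra copy.

(c), (d) Let $\phi$ be a bijective $\Theta_j$-map between conull subsets of $kR[C]$ and $kR[C']$. Remove a $\Theta$-invariant null set which contains $\La_j$ and the positions of all points outside these conull subsets. Each component of $G$, together with its tracks, lies in a single coset of $\Theta$. So what remains consists of almost all components with their tracks, and $\phi$ is a bijection over it.

Choose a Borel map $\pr$ which sends each point $x$ of a track to an endpoint of an edge whose track contains $x$, with $\pr(x)=x$ for $x\in A\cup B$. We apply $\pr$ to points of $kR[C]$ and $kR[C']$ through their positions. The fibres of $\pr$ have bounded size. By (B3), the vertices $\pr(x)$ and $\pr(\phi(x))$ are at distance at most $2$ in $G$.

Let $(v_i)_{i\in\ZZ}$ be a remaining component. Let $\Phi_i$ be the number of points which $\phi$ carries across the edge $\{v_i,v_{i+1}\}$ in the increasing direction, minus the number it carries in the decreasing direction. The sequence $(\Phi_i)$ is bounded. Counting the points over $v_i$ in the domain and in the range of $\phi$ gives
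\begin{equation}\label{eq-flux}
\Phi_i-\Phi_{i-1}=k\big(\mathbf 1_C(v_i)-\mathbf 1_{C'}(v_i)\big).
\end{equation}
If $C\in\{A,B\}$ and $C'=\emptyset$, then~\eqref{eq-flux} makes $(\Phi_i)$ unbounded. This proves (c).

If $C=A$, $C'=B$ and $k$ is odd, then by~\eqref{eq-flux} the parity of $\Phi_i$ alternates. So the edges with odd $\Phi_i$ form a perfect matching of the component. This matching does not depend on the direction in which the component was enumerated, and it is measurable when $\phi$ is. This contradicts Proposition~\ref{prop-model}(d).
\end{proof}

\section{Applications to equidecomposability and cancellation}\label{sec-app}

\subsection{Placing the blocks}

Fix a sequence $(i_m,j_m)_{m\ge1}$ which takes every value in $\NN\times\NN$ infinitely often.

\begin{proposition}\label{prop-place}
There is a countable family of blocks $(R_b,A_b,B_b)$, each having a stage $m\ge1$ and a colour in $\{0,1\}$, with the following properties.
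\begin{enumerate}[(a)]
\item There are finitely many blocks of stage $m$, equally many of each colour. They are translates of a single block of shape $j_m$, and they are within $2^{2-m}$ of $\La$.
\item The sets $R_b$ are pairwise disjoint and disjoint from $\La$. We put $E:=\La\cup\bigcup_bR_b$.
\item Let $T\subset\Iso(\RR^n)$ be finite. For all sufficiently large $j$, all sufficiently large $m$ with $j_m=j$, and each colour, there is a block $b$ of stage $m$ and of this colour such that
\begin{equation}\label{eq-isolated}
x\in R_b,\ \ga\in T,\ \ga(x)\in E\quad\Longrightarrow\quad\ga(x)\in R_b\text{ and }\ga\in\Theta_j.
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Gamma_j$ be the set of all isometries other than the translations by vectors in $\La_j-\La_j$. It is open, so it is the union of an increasing sequence of non-empty compact sets $\Gamma_{j,m}$.

We construct the stages in turn, together with numbers $\eps_m>0$, starting from $\eps_1=1$. At stage $m$ let $j=j_m$, and let $K$ be the union of $\La$ and of all earlier sets $R_b$. This set is porous. Call $x\in\RR^n$ \emph{good} for a tuple $T'\in(\Gamma_{j,m})^m$ if
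\begin{align*}
\ga(x+\La_j)\cap K&=\emptyset\quad\text{for all }\ga\in T'\cup\Theta_j,\\
\ga(x+\La_j)\cap(x+\La_j)&=\emptyset\quad\text{for all }\ga\in T'.
\end{align*}
This is an open condition on the pair $(T',x)$.

We claim that for each $T'$ the good points are dense. Let $\rho$ be the linear part of $\ga$. The first condition says that $\ga(x)$ avoids the closed nowhere dense set $K-\rho\La_j$. The second says that $\ga(x)-x\notin\La_j-\rho\La_j$. If $\ga$ is a translation, this holds for all $x$, since $\ga\in\Gamma_j$. Otherwise $x\mapsto\ga(x)-x$ is a non-constant affine map, and the compact set $\La_j-\rho\La_j$ contains no segment. So the second condition also holds on a dense open set, and the claim follows.

By compactness of $(\Gamma_{j,m})^m$, there are finitely many open balls inside $\{|x|<\eps_m\}$ such that for every $T'$ one of these balls consists of good points. We may assume that each ball is used for some $T'$. In each ball choose $6\Delta(m+|\Theta_j|)$ points of each colour, and call all the chosen points $x_1,\dots,x_J$. We choose them so that the conclusion of Lemma~\ref{lem-generic} holds for the thin set $\La_j$, and so that the sets $x_l+\La_j$ are pairwise disjoint. Almost every choice has these properties. The sets $x_l+\La_j$ are also disjoint from $K$, as $0\in\Theta_j$.

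By Lemma~\ref{lem-generic}, for each $T'$ and each colour there is a point $x_l$ of this colour which is good for $T'$ and satisfies
$$
\ga(x_l+\La_j)\cap(x_{l'}+\La_j)=\emptyset\quad\text{for all }\ga\in T'\cup\Theta_j\text{ and }l'\ne l.
$$
All these conditions are open in $T'$ and concern compact sets. Using compactness once more, we find $\de_m\in(0,\eps_m]$ such that the statements of this paragraph and the last one remain true when ``disjoint'' is replaced by ``at distance greater than $3\de_m$'', also in the definition of a good point.

Take a block of shape $j$ and accuracy $\de_m$. Its translates by $x_1,\dots,x_J$, with the corresponding colours, are the blocks of stage $m$. Put $\eps_{m+1}:=\de_m/2$.

The blocks of stage $m$ are within $2\eps_m\le2^{2-m}$ of $\La$, and (a) and (b) follow. Moreover, all blocks of later stages are within $\de_m$ of $\La\subset K$. Let $b$ be the block placed at the point $x_l$ chosen above for $T'$. Then $\ga(R_b)$ misses $E\setminus R_b$ for $\ga\in\Theta_j$, and it misses $E$ for $\ga\in T'$.

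Now let $T$ be finite. By Proposition~\ref{prop-tracks}(b), and since the sets $\Theta_j$ exhaust $\Theta$, we have $T\subset\Theta_j\cup\Gamma_j$ for all large $j$. For such $j$ and all large $m$, the set $T\setminus\Theta_j$ is contained in a tuple $T'\in(\Gamma_{j,m})^m$. This proves (c).
\end{proof}

\subsection{The sets $X(\eta,\xi)$}

\begin{proof}[Proof of Theorem~\ref{thm-family}]
Fix a vector $w$ with $|w|>\diam E$. For a block $b$ of stage $m$, let $\La_b\subset R_b$ be the corresponding translate of $\La_{j_m}$, and put
$$
C_b:=\begin{cases}\emptyset&\text{if the colour of $b$ is not $\eta(i_m)$},\\
A_b&\text{if the colour of $b$ is $\eta(i_m)$ and $\xi(i_m,j_m)=0$},\\
B_b&\text{if the colour of $b$ is $\eta(i_m)$ and $\xi(i_m,j_m)=1$}.\end{cases}
$$
We define
$$
X(\eta,\xi):=E\cup\Big(w+\Big(\La\cup\bigcup_b(\La_b\cup C_b)\Big)\Big).
$$
By (B1) and Proposition~\ref{prop-place}(a), these sets are compact and depend continuously on $(\eta,\xi)$. Each of them contains $E$ and is contained in $E\cup(w+E)$, so they cover each other by translations. They have the same positive measure: at each stage exactly half of the blocks contribute a non-empty set $C_b$, and all the sets $A_b$ and $B_b$ of this stage have equal measure.

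For $x\in E$ we say that the points $x$ and $w+x$ have position $x$. Then the part of $X(\eta,\xi)$ with positions in $R_b$ consists of $R_b[C_b]$ and of the null set $w+\La_b$, which does not depend on $(\eta,\xi)$.

To prove (b), apply the maps of Lemma~\ref{lem-block}(a), or their inverses, in each block where the two sets differ, and fix all other points. As $S$ is the same for all blocks, only finitely many translations are used.

If $\xi_j=\xi'_j$ for all but finitely many $j$, then $X(\eta,\xi)$ and $X(\eta,\xi')$ differ only in blocks of finitely many shapes. In this case Lemma~\ref{lem-block}(b) gives in the same way a Borel equidecomposition by translations. This proves one implication in (c).

For the remaining statements, suppose that $kX(\eta,\xi)$ and $kX(\eta',\xi')$ are essentially equidecomposable. Then there is a bijection $\phi$ between conull subsets of these sets which is piecewise an isometry, with finitely many pieces. Every point differs from its position by one of finitely many vectors. Hence there is a finite symmetric set $T\subset\Iso(\RR^n)$ such that $\phi$ moves each position by an element of $T$.

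Let $b$ be a block of shape $j$ which satisfies~\eqref{eq-isolated}. Since $T$ is symmetric, both $\phi$ and $\phi^{-1}$ preserve the property of having position in $R_b$. So $\phi$ induces a bijective $\Theta_j$-map between conull subsets of $kR_b[C_b]$ and $kR_b[C'_b]$, where $C_b'$ is defined from $(\eta',\xi')$. This map is measurable if $\phi$ is.

Suppose that $k=1$ and $\eta(i)\ne\eta'(i)$ for some $i$. By Proposition~\ref{prop-place}(c) we can take $b$ of colour $\eta(i)$, at a stage $m$ with $i_m=i$. Then $C_b\in\{A_b,B_b\}$ and $C'_b=\emptyset$, which contradicts Lemma~\ref{lem-block}(c). This proves (a).

Finally, suppose that $k$ is odd, $\phi$ is measurable, $\eta=\eta'$, and $\xi_j\ne\xi'_j$ for infinitely many $j$. Choose such a $j$ which is large enough for Proposition~\ref{prop-place}(c), and choose $i$ with $\xi(i,j)\ne\xi'(i,j)$. We can take $b$ of colour $\eta(i)$, at a stage $m$ with $(i_m,j_m)=(i,j)$. Then $\{C_b,C'_b\}=\{A_b,B_b\}$, which contradicts Lemma~\ref{lem-block}(d). This completes the proof of (c).
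\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Take $X=X(\eta,\xi)$ and $Y=X(\eta,\xi')$, where $\eta$ is arbitrary, $\xi$ is identically $0$, and $\xi'$ is identically $1$.
\end{proof}

\subsection{What remains true of Gardner's conjecture}

A \emph{graphing} is a measure-preserving Borel graph on a standard space of finite measure. A graphing generated by restrictions of elements of a countable amenable group is hyperfinite~\cite{OW}. A \emph{fractional perfect matching} is a non-negative function on the edges whose sum at every vertex is $1$. We use the following results of Bowen, Kun and Sabok~\cite[Theorem 1.1 and Section 2]{BKS1} about a locally finite hyperfinite bipartite graphing. All conclusions hold almost everywhere.
\begin{enumerate}[(i)]
\item If it has a perfect matching, then it has a measurable fractional perfect matching.
\item If its balls grow superlinearly, then it is one-ended.
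\item If it is one-ended and has an everywhere positive measurable fractional perfect matching, then it has a measurable perfect matching.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm-positive}]
It is enough to find the equidecompositions almost everywhere. Indeed, the exceptional set can be enlarged to a null set invariant under the countable group generated by all the isometries involved, and on this null set we can use the given equidecomposition. For the same reason we may treat $X$ and $Y$ as Borel sets, and we may assume that they are not null.

Let $T$ be the finite set of isometries in the given equidecomposition, and join $x\in X$ to $\ga(x)\in Y$ for $\ga\in T$. By (i), the resulting graphing on $X\sqcup Y$ has a measurable fractional perfect matching $\phi$.

(a) We follow the extreme point method of~\cite{BKS1}. The measurable fractional perfect matchings form a weakly compact convex subset of $L^2$, so we may assume that $\phi$ is an extreme point. Consider the graphing spanned by the edges with $0<\phi<1$. It has no vertices of degree $1$. It is acyclic a.e., since otherwise we could alternately add and subtract a small constant along a non-null measurable family of disjoint even cycles. An acyclic hyperfinite graphing has average degree at most $2$, so almost all components are bi-infinite paths.

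Along such a path, $\phi$ alternates between two values $\alpha$ and $1-\alpha$. If $\alpha\ne\frac12$ on a non-null set of paths, then the edges with the larger value form a measurable set, and we can again perturb $\phi$ in both directions. Hence $2\phi$ is integer-valued a.e., and it defines a measurable equidecomposition of $2X$ with $2Y$.

(b) Let $Q\subset X$ be an open axis-parallel cube of side $\ell$. Choose rationally independent numbers $\alpha_1,\alpha_2,\alpha_3$ with $0<\alpha_2,\alpha_3<\alpha_1<\ell/2$. Let $T'$ be a finite symmetric set of non-zero vectors which contains the vectors $\alpha_ie_1$ and is such that each point of $X$ can be moved into $Q$ by an element of $T'$.

For distinct $x,x'\in X$ put $\kappa(x,x'):=1/(|T'|+1)$ if $x'-x\in T'$, and $\kappa(x,x'):=0$ otherwise. Choose $\kappa(x,x)>0$ so that $\sum_{x'}\kappa(x,x')=1$. Since $\kappa$ is symmetric,
$$
\psi(x,y):=\sum_{x'}\kappa(x,x')\phi(x',y)
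$$
is a measurable fractional perfect matching. Its support is a graphing of bounded degree. It is hyperfinite, because an amenable group of isometries together with translations generates an amenable group.

In this graphing, any $x,x'\in X$ with $x'-x\in T'$ have a common neighbour. Starting from a point of $Q$, we can add $\alpha_2e_1$ or $\alpha_3e_1$ and stay in $Q$, after first subtracting $\alpha_1e_1$ if necessary. By rational independence, balls grow at least quadratically. Now (ii) and (iii) give a measurable perfect matching, which is the required equidecomposition.
\end{proof}

\end{document}
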